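\documentclass[11pt,leqno]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\kin}{kin}
\DeclareMathOperator{\df}{def}

\title{A depinning transition for the $(1+1)$-dimensional\\ directed polymer with heavy-tailed disorder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the ground state of a directed polymer with quadratic energy in a Poisson field of weights with tail $x^{-\alpha}$, and attract it to a line by the potential $u(1+|x|)^{-s}$. For $2<\alpha<5$ we prove that a weak attraction leaves the energy per unit length unchanged if and only if $s\ge(2\alpha-4)/(\alpha+1)$. In particular, a short-range defect line pins the polymer only above a strictly positive threshold. This is the opposite of what happens in the slow bond problem for the solvable light-tailed models. For $\alpha\ge5$ we show that every attraction with $s<1$ pins. The main estimate is a Hardy-type inequality, with the optimal power, in which the disorder plays the part of the kinetic term. On the way we prove the Flory exponents of the model for all $2<\alpha<5$.
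\end{abstract}

\section{Introduction}
\subsection{The model}
Fix $\alpha>2$. Let $\Pi$ be a Poisson process of points $(t,x,w)\in\R\times\R\times[1,\infty)$ with intensity $\alpha w^{-1-\alpha}\,\dd t\,\dd x\,\dd w$. We call $w$ the weight of the point $(t,x)$. A \emph{path} is a function $\pi:[t_0,t_1]\to\R$ with square integrable derivative. We write $\Delta t=t_1-t_0$, $\Delta x=\pi(t_1)-\pi(t_0)$ and $\osc(\pi)=\max_t|\pi(t)-\pi(t_0)|$. The value of a path is
\[
A(\pi)=\sum_{\substack{(t,x,w)\in\Pi\\ t_0<t\le t_1,\ \pi(t)=x}}w\;-\;\frac12\int_{t_0}^{t_1}\pi'(t)^2\,\dd t .
\]
For space-time points $p,q$, let $L(p,q)$ be the largest value of a path from $p$ to $q$. Maximizers exist and are called \emph{geodesics}. The \emph{deficiency} of a path from $p$ to $q$ is
\[
\df(\pi)=L(p,q)-A(\pi)\ge0 .
\]
We put $L_T=L((0,0),(T,0))$. By superadditivity, $\Lambda=\lim_T\E L_T/T=\sup_T\E L_T/T$ exists. It is finite because $\alpha>2$.

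A Flory argument \cite{Z90,K91,BBP07}, supported by the simulations of \cite{GLBR}, predicts that for $2<\alpha<5$ the energy and the path fluctuate with exponents
\begin{equation}\label{flory}
\chi=\frac{3}{2\alpha-1},\qquad \xi=\frac{1+\chi}2=\frac{\alpha+1}{2\alpha-1},
\end{equation}
and that the KPZ values $1/3$, $2/3$ take over at $\alpha=5$. Dey and Zygouras \cite{DZ16} extended this prediction to a phase diagram in $\alpha$ and the temperature, and proved it in the diffusive regime. For $\alpha<2$ they proposed the variational problem above, with weights in all of $(0,\infty)$, as the scaling limit of the lattice polymer in the superdiffusive region. Berger and Torri \cite{BT19a,BT19b} proved this; see also \cite{HM07,AL11}.

For $\alpha>2$ that variational problem is infinite because of the small weights. Our $L$ is the same problem with the small weights cut off. The range $2<\alpha<5$ is singled out as open in \cite{BT19a}. Results on first-order growth were obtained in \cite{GGN,BSV}, and the second of these papers works with the present model.

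In this article we show that the heavy-tailed phase has a phase transition which the solvable KPZ models lack. For $u\ge0$ and $s>0$, add to the value of each path the reward
\[
u\int\varphi_s(\pi(t))\,\dd t,\qquad\varphi_s(x)=(1+|x|)^{-s}.
\]
Let $L^u$ and $\Lambda(u)$ be the resulting analogues of $L$ and $\Lambda$, and define the pinning threshold
\[
u_c(s)=\sup\{u\ge0:\ \Lambda(u)=\Lambda\}.
\]
The constant path shows that $u_c(s)\le\Lambda$.

For a short-range defect and light-tailed disorder, whether the threshold vanishes is the \emph{slow bond problem} of Janowsky and Lebowitz \cite{JL92}. Basu, Sidoravicius and Sly \cite{BSS14} proved that it does vanish for Poissonian last passage percolation with unit weights and for exponential last passage percolation. For the lattice polymer with a defect line see \cite{AY15}. Scaling criteria for a positive threshold were proposed in the physics literature \cite{LF86,HN95}. We are not aware of an earlier proof that i.i.d.\ bulk disorder produces a positive threshold in dimension $1+1$.

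We will prove the following. Put
\[
s_\alpha=\frac{2\alpha-4}{\alpha+1},
\]
and note that $s_\alpha<1$ exactly when $\alpha<5$.

\begin{thm}[Depinning transition]\label{thm:main}\leavevmode
\begin{itemize}
\item If $2<\alpha<5$, then $u_c(s)>0$ if and only if $s\ge s_\alpha$. In particular, every bounded attraction of finite range has a strictly positive threshold.
\item If $\alpha\ge5$, then $u_c(s)=0$ for every $s<1$.
\end{itemize}
\end{thm}

The positivity of the threshold comes from an inequality that holds for all paths at once.

\begin{thm}[$2<\alpha<5$, $s_\alpha\le s<1$]\label{thm:hardy}
Let $\xi$ be as in \eqref{flory}. There are $u_0>0$, $C<\infty$ and random variables $G_T\ge0$, $T\ge1$, with $\E G_T\le CT^{1-s\xi}$, such that every path $\pi$ on $[0,T]$ satisfies
\[
u_0\int_0^T\frac{\dd t}{(1+|\pi(t)|)^{s}}\;\le\;\df(\pi)+G_T .
\]
\end{thm}

Thus $0\le L^u-L\le G_T$ for $u\le u_0$, uniformly in the endpoints. Since $1-s_\alpha\xi=\chi$, a weak defect with $s>s_\alpha$ is invisible even on the scale $T^\chi$ of the fluctuations. For $u\le u_0/2$ the optimal path has deficiency at most its reward, so it satisfies $\int\varphi_s(\pi)\le 2G_T/u_0$. It therefore spends a vanishing fraction of its time near the line.

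Both theorems rest on the exponents \eqref{flory}, which we prove as well. Let $\gamma_T$ be a geodesic for $L_T$.

\begin{thm}[Exponents]\label{thm:exp}
If $2<\alpha<5$ and $\chi,\xi$ are given by \eqref{flory}, then for $T\ge1$
\[
cT^\chi\le\E|L_T-\E L_T|,\qquad \E|L_T-\Lambda T|\le CT^\chi,\qquad cT^\xi\le\E\osc(\gamma_T)\le CT^\xi .
\]
If $\alpha\ge5$, the upper bounds hold for every $\chi\in(1/3,1)$, with $\xi=(1+\chi)/2$.
\end{thm}

\subsection{Heuristics}
A path kept within distance $R$ of the line loses about $R^{\chi/\xi}$ in each time interval of length $R^{1/\xi}$. Its loss per unit time is
\[
R^{-(1-\chi)/\xi}=R^{-s_\alpha}.
\]
If it is spread evenly over $[-R,R]$, the defect pays it about $uR^{-\min(s,1)}$ per unit time. When $s<s_\alpha$ the gain wins for large $R$, however small $u$ is. When $s\ge s_\alpha$ and $s_\alpha<1$, the loss wins at every $R$ once $u$ is small. This is the comparison made in \cite{LF86,HN95}. With the KPZ exponents the loss is $1/R$, which is why the slow bond problem is marginal.

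The difficulty is the assumption that the path is spread evenly. A path is free to approach the line only at those times when this happens to be cheap, and it can make that choice on every scale.

\subsection{Strategy}
Theorem \ref{thm:exp} starts from a coupling. Two sources at distance $a$ compete for the best path, and their territories are separated by a competition interface (cf.\ \cite{FP05}). We delete a strip of the environment along this interface and close the gap. The law of the environment does not change, and the sources move closer by one unit. The optimal value is harmed only when the two sources are nearly tied, and then only by a local amount. It follows that spatial increments are at most diffusive.

We feed this bound into an induction over scales. It shows that fluctuations present at one scale grow at most with exponent $1/3+\eps$ afterwards. If $\alpha<5$, they are overtaken by the large weights that appear at the next scale. Multiscale variance bounds for non-solvable models were obtained by other methods in \cite{BSS26,ABR}.

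For Theorem \ref{thm:hardy} we consider the largest possible excess of reward over deficiency in a time interval. This quantity is subadditive, so a bound with probability $3/4$ gives exponential tails, as in the Hoffmann-J{\o}rgensen inequality \cite{HJ74}. If it is small on each of $K$ consecutive blocks, then any profitable path has the same contacts with the line as some path of tiny deficiency. All such paths pass through a bounded number of large weights. Averaging over the position of the line, we find that together they meet it in only about $K^{1-\xi}$ blocks. The induction closes because $1-\xi<\chi$, which is the condition $\alpha<5$.

\subsection{What is not proved}
We treat the continuum ground state only. Exact shear invariance is used throughout, as in \cite{BCK14}, and the results are not transferred to the nearest-neighbor polymer of \cite{DZ16}. Convergence in law of $T^{-\chi}(L_T-\Lambda T)$, the analogue for this model of the question in \cite{BT19a}, is not established. For $\alpha>5$ and $s\ge1$ we expect $u_c=0$, as in \cite{BSS14}, but this case is marginal and our bounds do not decide it.

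\subsection{Roadmap}
The coupling is in Section \ref{sec:couple} and the induction step in Section \ref{sec:step}. Theorem \ref{thm:exp} is proved in Section \ref{sec:exp}. Section \ref{sec:contact} counts contacts with a line, and Section \ref{sec:main} proves Theorems \ref{thm:main} and \ref{thm:hardy}. One auxiliary estimate is left to the appendix.

We write $\kin(p,q)=(\Delta x)^2/(2\Delta t)$ and $\|\cdot\|_q$ for the $L^q(\pr)$ norm. The constants $c,C$ may change from line to line. Three elementary facts are used freely.
\begin{itemize}
\item \emph{Units.} Dividing time by $\ell$, weights by $S$ and space by $\sqrt{S\ell}$ preserves the form of $A$. We call this working in units $(\ell,S)$.
\item \emph{Symmetries.} The law of $\Pi$ is invariant under translations, under reflections of space or time, and under $(t,x)\mapsto(t,x-a(t))$ for deterministic $a$. In particular, $A(\pi)+v\Delta x-v^2\Delta t/2$ is the value of $\pi(t)-vt$ in a copy of the environment.
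\item \emph{Crossing.} Two paths on the same interval satisfy $A(\pi\vee\pi')+A(\pi\wedge\pi')=A(\pi)+A(\pi')$.
\end{itemize}

\section{Moving two sources closer together}\label{sec:couple}
In this section and the next, the environment is any Poisson process with intensity $\dd t\,\dd x\,\nu(\dd w)$, where $\nu$ is a finite measure on $(0,\infty)$ with bounded support.

Fix $n\ge1$ and, in this section only, discard all points with times outside $(1,n]$. Put
\[
h_a(z)=L((0,a),z),\qquad f(z)=\sup_yL(z,(n,y)),\qquad g(a)=f((0,a)).
\]
Let $\gamma$ be a maximizer for $g(0)$. For $z=(t,x)$ write $z'=(t,x+1)$. Define
\begin{equation}\label{Omega}
\Omega=\max_z\,\max\big\{h_0(z)-h_0(z'),\ g(0)-h_0(z')-f(z')\big\},
\end{equation}
where $z$ runs over the Poisson points on $\gamma$. We set $\Omega=0$ if there are none. In all cases $\Omega\ge0$.

\begin{lem}\label{lem:couple}
For integers $a\ge1$ and $q\ge2$, we have $\|g(a)-g(0)\|_q\le2q\sqrt a\,\|\Omega\|_q$.
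\end{lem}

\begin{proof}
Fix $c\in\R$ and put $B_a=g(0)-g(a)$. The function $x\mapsto h_a(t,x)-h_0(t,x)$ is continuous, and it is nondecreasing by crossing. It does not depend on a Poisson point at time $t$, whose weight cancels. Hence
\[
Y_t=\inf\{x:\ h_a(t,x)+c\ge h_0(t,x)\}\in[-\infty,\infty]
\]
is a predictable process.

Build a new environment as follows. Keep a point $(t,x)$ if $x\ge Y_t$. Delete it if $Y_t-1\le x<Y_t$. Move it to $(t,x+1)$ if $x<Y_t-1$. The compensator of the new point process is again $\dd t\,\dd x\,\nu(\dd w)$. A marked point process with this deterministic compensator is Poisson \cite{J75}, so the new environment has the same law as the old one. Let $\tilde g$ be its version of $g$. We claim that
\begin{equation}\label{couple}
\max\{\tilde g(1),\tilde g(a)+c\}\ \ge\ \max\{g(0),g(a)+c\}-\Omega\,\mathbf 1\{0<B_a-c\le\Omega\}.
\end{equation}

Suppose that $h_a(z)+c\ge h_0(z)$. Then the same inequality holds at every point of a geodesic from $(0,a)$ to $z$, for otherwise switching to the source $0$ would contradict it at $z$. So all Poisson points on this geodesic are kept. If $B_a\le c$, this applies to the maximizer for $g(a)$, and \eqref{couple} follows.

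Now let $B_a>c$. By the same switching argument, every point $(t,x)$ of $\gamma$ has $x<Y_t$. If no Poisson point on $\gamma$ is deleted, the path $\gamma+1$ shows that $\tilde g(1)\ge g(0)$. Otherwise let $z$ be the last deleted one. Then $h_a(z')+c\ge h_0(z')$. In the new environment, follow a geodesic from $(0,a)$ to $z'$ and then follow $\gamma+1$. This gives
\[
\tilde g(a)+c\ge h_a(z')+c+g(0)-h_0(z)\ge g(0)-\Omega .
\]
In the old environment, $g(a)+c\ge h_0(z')+f(z')\ge g(0)-\Omega$, that is, $B_a-c\le\Omega$. This proves \eqref{couple}.

Take expectations in \eqref{couple}. By translation invariance,
\[
\E(B_a-c)_+-\E(B_{a-1}-c)_+\le\E\big[\Omega\,\mathbf 1\{B_a-\Omega\le c<B_a\}\big].
\]
Integrate against $q(q-1)c^{q-2}\,\dd c$ over $c>0$, and put $b_a=\|(B_a)_+\|_q$. H\"older's inequality gives
\[
b_a^q-b_{a-1}^q\le q^2\|\Omega\|_q^2\,b_a^{q-2}.
\]
Hence $b_a^2\le b_{a-1}^2+q^2\|\Omega\|_q^2$. Since $b_0=0$ and $B_a$ has a symmetric law, the lemma follows.
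\end{proof}

\section{Passing from one scale to the next}\label{sec:step}
Let $\rho=20$, let $\delta_0>0$ be the constant fixed in Lemma \ref{lem:upper}, and let $r$ be a large integer. We call an environment \emph{regular with drift $\mu\ge0$} if all its weights are at most $1$ and the following two conditions hold.
\begin{itemize}
\item[(R1)] With probability at least $1-\delta_0$, every path in $[0,2]\times[-\rho,\rho]$ with $\Delta t\le1$ satisfies $A(\pi)-\mu\Delta t+|\Delta x|\le1$.
\item[(R2)] Let $Z=\sup\{\mu\Delta t-\kin(p,q)-L(p,q)\}$, the supremum being over $p\in[0,1]\times[-1,1]$ and $q$ with $|\Delta x|\le\Delta t\le1$. Then $\pr(Z>x)\le x^{-r}$ for $x\ge1$.
\end{itemize}
When an environment is regular in other units, we still quote its drift in the original units.

The first condition improves itself. The proof is given in Appendix \ref{sec:aux}.

\begin{lem}\label{lem:upper}
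There are absolute constants $\delta_0,C$ with the following property. Assume that the weights are at most $1$ and that {\rm(R1)} holds with some $\mu\ge0$. Let
\[
U_n=\sup\big\{A(\pi)-\mu\Delta t+\tfrac12\osc(\pi)\big\},
\]
the supremum being over paths that start in $[0,1]\times[-1,1]$ and have $\Delta t\le n$. Then $\E e^{U_n}\le e^{Cn}$ for $n\ge1$.
\end{lem}

\begin{prop}\label{prop:step}
For $\chi_0\in(1/3,1)$ there are $r$ and $K_0$ with the following property. Let the environment be regular with drift $\mu$, and let $K\ge K_0$ be an integer. Then there is $\mu'\ge0$ with $|\mu'-\mu|\le K$ such that, for every $S\in[K^{\chi_0},K]$, the environment is regular in units $(K,S)$ with drift $\mu'$. Moreover, {\rm(R1)} holds there with $\delta_0/2$ in place of $\delta_0$.
\end{prop}

\begin{proof}
Fix $\eps>0$ with $1/3+5\eps\le\chi_0$. Put $q=r-3$ and $N=K+4$. Constants in \emph{exponents} may depend on $\eps$ but not on $r$. Other constants may depend on both. We take $r$ large in terms of $\eps$, and then $K$ large.

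\medskip\noindent\textbf{Step 1. Local bounds.}
For integers $j,c,v$, let $U_n(j,c,v)$ and $Z(j,c,v)$ denote $U_n$ and $Z$ computed in the coordinates $(t-j,\,x-c-v(t-j))$. Put
\[
\Xi=1+\sup_{-3\le j\le N+8,\ c,v\in\Z}\Big(\max\{U_4,\,U_N/K,\,Z\}(j,c,v)-K^{-3}(|c|+|v|)\Big)_+ .
\]
A union bound gives $\pr(\Xi>x)\le CK^7x^{2-r}$ for $x\ge C$. Hence $\|\Xi\|_q\le CK^{7/q}$.

Write $\Xi(x,v)=\Xi+K^{-3}(|x|+|v|)$. Consider paths, or pairs of points, that start at position $x$ at a time in $[-3,N+3]$. Rounding slopes to integers, we have
\begin{align}
A(\pi)&\le\mu\Delta t-v\Delta x+v^2\Delta t/2+C\,\Xi(x,v)&&(\Delta t\le4,\ v\in\R),\label{up}\\
L(p,q)&\ge\mu\Delta t-\kin(p,q)-C\,\Xi(x,\Delta x/\Delta t)&&(\Delta t\le4),\label{low}\\
A(\pi)+\tfrac12\osc(\pi)&\le\mu\Delta t+CK\,\Xi(x,0)&&(\Delta t\le N).\label{crude}
\end{align}
Comparing \eqref{low} with the oscillation term in $U_4$ shows that a geodesic of duration $1$ and slope $v$ stays within $C\,\Xi(x,v)$ of its chord.

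For integers $0\le j\le n\le N$ define
\[
f_j(x)=\sup_yL((j,x),(n,y)),\qquad g_j(x)=\mu+\sup_y\big\{f_{j+1}(y)-(y-x)^2/2\big\}\quad(j<n).
\]
Thus $g_j-\mu$ is $f_j$ with the points of the first time unit discarded. By \eqref{low} and \eqref{crude},
\[
|f_j(x)-\mu(n-j)|\le CK\,\Xi(x,0),
\]
and the maximizers for $f_j(x)$ and $g_j(x)$ stay within $CK\,\Xi(x,0)$ of $x$. Along them, for chords of duration at least $1$, the errors in \eqref{up} and \eqref{low} are therefore at most $C\,\Xi(x,0)$. Applying this to the first time unit gives
\begin{equation}\label{fg}
|f_j(x)-g_j(x)|\le C\,\Xi(x,0).
\end{equation}

\medskip\noindent\textbf{Step 2. Spatial increments.}
We show that
\begin{equation}\label{incr}
\Big\|\max_{|y-x|\le a}|f_j(y)-f_j(x)|\Big\|_q\le CK^{C/q}\sqrt a\qquad(1\le a\le K^3).
\end{equation}

Let $\gamma$ be the maximizer for $g_0(0)$, extended as a constant to time $n+1$. Let $\Omega$ be as in \eqref{Omega}, and put $V=\max_j|\gamma(j+1)-\gamma(j)|$. We first claim that
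\begin{equation}\label{OmV}
\Omega\le C(\Xi+V).
\end{equation}
Work in the environment restricted to the times $(1,n]$, and credit each path with $\mu$ per unit of time spent outside this interval. Then \eqref{up} still holds for subpaths of $\gamma$, and \eqref{low} still holds too. To see this, apply each bound to the part of the subpath, or of the chord, that lies in $(1,n]$.

Let $z=(t,\gamma(t))$ with $1<t\le n$. Let $p_-$ and $p_+$ be the points of $\gamma$ at times $t-1$ and $t+1$, and let $d$ be the distance from $z$ to the midpoint of their chord. We have
\[
\kin(p_-,z)+\kin(z,p_+)=\kin(p_-,p_+)+d^2 .
\]
Apply \eqref{up} to the two halves and \eqref{low} to the whole. This gives $d^2\le C\Xi$. Rerouting $\gamma$ through $z'$ between $p_-$ and $p_+$ therefore costs at most $C\Xi$, which bounds the second term in \eqref{Omega}. Rerouting only the first half bounds the first term by $C\Xi+|\gamma(t)-\gamma(t-1)|$. This is at most $C(\Xi+V)$ by the chord estimate of Step 1, and \eqref{OmV} follows.

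Put $\omega=1+\max_{n\le N}\|\Omega\|_q$, which is finite since $V\le CK\Xi$. For integers $x$ and $a\ge1$ let
\[
O_j(x,a)=\max_{|y-x|\le a}|g_j(y)-g_j(x)| .
\]
The function $g_j(y)+y^2/2$ is convex. So $O_j(x,a)$ is at most $C$ plus $C$ times the corresponding maximum over integers $y$ with $|y-x|\le a+1$. Lemma \ref{lem:couple} now gives $\|O_j(x,a)\|_q\le C\omega a^{1/2+1/q}$. Consequently
\[
\Theta=\sup_{j,x,a}\frac{O_j(x,a)}{a^{3/4}(1+|x|)^{2/q}}\qquad\text{satisfies}\qquad\|\Theta\|_q\le CK^{1/q}\omega .
\]

Let $x=\gamma(j)$ and $v=\gamma(j+1)-x$. By \eqref{fg} and \eqref{up},
\[
g_j(x)-C\Xi\le\mu-v^2/2+f_{j+1}(x+v)\le g_j(x+v)-v^2/2 .
\]
Since $|x|\le CK\Xi$, we obtain $V^2\le C\Xi+C(V+2)^{3/4}\,\Theta\,(K\Xi)^{2/q}$. Hence
\[
V\le C\Xi+C\,\Theta^{4/5}(K\Xi)^{2/q}.
\]
H\"older's inequality and \eqref{OmV} give $\omega\le CK^{C/q}\omega^{4/5}$, so $\omega\le CK^{C/q}$. Together with \eqref{fg} and translation invariance, this proves \eqref{incr}.

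\medskip\noindent\textbf{Step 3. Concentration with a free endpoint.}
Call an event \emph{likely} if its probability is at least $1-K^{C-\eps q}$. An intersection of $K^C$ likely events is likely, and so is $\{\Xi\le K^\eps\}$. Put $F_n=\sup_yL((0,0),(n,y))$. Suppose that, for some $\mu'\ge0$ and $K^{1/3}\le\sigma\le K^{3/2}$, it is likely that
\begin{equation}\label{conc}
|F_n-\mu'n|\le\sigma\qquad\text{for all integers }n\le N .
\end{equation}
By Step 1 this holds with $\mu'=\mu$ and $\sigma=CK^{1+\eps}$. We show that it then holds, with a new drift, for $C\sigma'$ in place of $\sigma$, where $\sigma'=CK^\eps(\sigma K)^{1/4}$.

Let $\theta=\sqrt{\sigma/K}$. By shear invariance, $\sup_x\{L((0,0),(j,x))\pm\theta x\}$ has the law of $F_j+\theta^2j/2$. Using also \eqref{incr} with $a=1$, it is likely that for all $j\le n\le N$ and $|x|\le K^3$,
\[
L((0,0),(j,x))\le\mu'j+C\sigma-\theta|x|,\qquad f_j(x)\le\mu'(n-j)+2\sigma .
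\]
Add these bounds and compare with \eqref{conc}. At integer times the maximizer for $F_n$ lies within $C\sigma/\theta$ of the origin. By the chord estimate, it is likely to stay in $[-a,a]$ throughout, where $a=C\sqrt{\sigma K}$.

Consider the best value from $(0,0)$ among paths in $[-a,a]$, and the best value from $(0,3a)$ among paths in $[2a,4a]$. These are independent and identically distributed. They are likely to equal $f_0(0)$ and $f_0(3a)$. By \eqref{incr}, they are therefore likely to differ by at most $K^\eps\sqrt a=\sigma'$. If $m_n\ge0$ is their median, it is likely that $|F_n-m_n|\le\sigma'$.

Next split the interval $[0,n+n']$ at time $n$. It is likely that $F_{n+n'}-F_n$ lies between the minimum and the maximum on $[-a,a]$ of the function $f_n$ for the terminal time $n+n'$. By \eqref{incr},
\[
|m_{n+n'}-m_n-m_{n'}|\le C\sigma' .
\]
Put $e_n=m_n-nm_N/N$, so that $e_0=e_N=0$, and choose $n$ with $|e_n|$ maximal. If $2n\le N$, then $|e_{2n}|\ge2|e_n|-C\sigma'$. Otherwise $|e_{2(N-n)}|\ge2|e_n|-3C\sigma'$. In both cases $|e_n|\le3C\sigma'$. So \eqref{conc} holds with drift $m_N/N$ and error $C\sigma'$.

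The map $\kappa\mapsto(1+\kappa)/4+\eps$ is a contraction with fixed point $1/3+4\eps/3$. After a number of iterations depending only on $\eps$, we reach \eqref{conc} with $\sigma=K^{1/3+2\eps}$. We fix these values of $\sigma$ and $\mu'$, and the corresponding $a=CK^{2/3+\eps}$. Comparison with Step 1 gives $|\mu'-\mu|\le CK^\eps$.

\medskip\noindent\textbf{Step 4. Condition (R1).}
Let $S_0=K^{1/3+3\eps}$ and $S_0\le S\le K$, and put $\theta=\sqrt{S/K}$. In the old units we must show that
\[
A(\pi)-\mu'\Delta t+\theta|\Delta x|\le S
\]
for all paths in $[0,2K]\times[-\rho\sqrt{SK},\rho\sqrt{SK}]$ of duration at most $K$.

Suppose the path starts at $(t_0,x)$. Extend it backward to $(\lfloor t_0\rfloor-1,\lfloor x\rfloor)$ and forward, at the same position, to an integer time. Use geodesics for both extensions. By \eqref{low} and stationarity, it is likely that each such extension changes $A-\mu'\Delta t\pm\theta\Delta x$ by no less than $-CK^\eps$.

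There are at most $K^C$ starting points and durations for the extended path. By \eqref{conc} and shear invariance, it is likely that all extended paths satisfy
\[
A-\mu'\Delta t\pm\theta\Delta x\le\sigma+\theta^2N/2 .
\]
The total is less than $S$ for large $K$. This proves (R1) with $\delta_0/2$.

In particular, Lemma \ref{lem:upper} applies in units $(K,S_0)$. For $x\ge K^\eps S_0$, with probability at least $1-e^{-K^\eps/2}$,
\begin{equation}\label{strongup}
A(\pi)\le\mu'\Delta t+x\quad\text{for all paths from }\{0\}\times[-K^3,K^3]\text{ with }\Delta t\le K .
\end{equation}

\medskip\noindent\textbf{Step 5. Condition (R2).}
Put $D_n=\mu'n-L((0,0),(n,0))$. We claim that
\begin{equation}\label{Dtail}
\pr(D_n>21x)\le K^C(x/S_0)^{-r}\qquad(n\le K,\ x\ge K^\eps S_0).
\end{equation}

Suppose first that $x\ge K^3$. We have $D_n\le\sum_{j<n}Z(j,0,0)_++CK^{1+\eps}$, and the summands are independent. If $D_n>x$, then either one summand exceeds $x/2$ or two of them exceed $x/(4K)$. This has probability at most
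\[
K(2/x)^r+K^2(4K/x)^{2r}\le CK^2x^{-r}.
\]

Now let $x\le K^3$. Take $\lceil K^\eps\rceil$ strips of half-width $a$, centered at $0,3a,6a,\dots$. The best values from their centers, among paths that stay in the strips, are independent. Each is at least $\mu'n-\sigma$ with probability at least $1/2$. Applying \eqref{incr} on the union of the strips,
\[
\pr(F_n<\mu'n-x)\le2^{-K^\eps}+K^C(x/S_0)^{-q}.
\]
The right side is at most $K^C(x/S_0)^{-r}$, because $x\le K^3$ and $r-q=3$.

To fix the endpoint, let $\theta^2n=6x$, and let $y$ maximize $\Phi(y)+\theta y$, where $\Phi(y)=L((0,0),(n,y))$. Use shear invariance, the last bound and \eqref{strongup}. Outside an event of the probability allowed in \eqref{Dtail},
\[
\Phi(y)+\theta y\ge\mu'n+\theta^2n/2-x,\qquad\Phi(y)+\theta'y\le\mu'n+\theta'^2n/2+x\quad(\theta'=\theta/2,\,2\theta).
\]
These inequalities imply $0\le y\le2\theta n$ and $\Phi(y)\ge\mu'n-10x$. By time reversal, there is likewise $y'\in[0,2\theta n]$ with $L((0,y'),(n,0))\ge\mu'n-10x$. By crossing,
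\[
L((0,0),(n,0))+L((0,y'),(n,y))\ge2\mu'n-20x .
\]
The second term is at most $\mu'n+x$ by \eqref{strongup}. This proves \eqref{Dtail}.

Finally, consider a pair $p,q$ that occurs in (R2) in units $(K,S)$. In the old units its slope is at most $1$. If $\Delta t>4$, route a path through two points of $\Z^2$ nearest to the chord, at time distance between $1$ and $2$ from $p$ and from $q$. This adds at most $C$ to the kinetic energy. If $\Delta t\le4$, use the old (R2) directly.

In both cases $\mu'\Delta t-\kin(p,q)-L(p,q)$ is at most $CK^\eps$ plus $C$ times the maximum of $K^C$ variables. By shear invariance, each of these is distributed as $Z_+$ or as some $(D_n)_+$. Since $S\ge K^{2\eps}S_0$, the new variable $Z$ satisfies
\[
\pr(Z>x)\le CK^{C-2\eps r}x^{-r}\le x^{-r}\qquad(x\ge1),
\]
once $r$ and then $K$ are large.
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:exp}
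We return to $\Pi$. In this section $\chi$ is any number in $(1/3,1)$ with $\chi\ge3/(2\alpha-1)$, and $\xi=(1+\chi)/2$. The \emph{natural units at scale $\ell\ge1$} are the units $(\ell,\ell^\chi)$, in which the unit of space is $\ell^\xi$. In these units, points of weight greater than $y\ge1$ have density
\[
\ell^{1+\xi-\alpha\chi}y^{-\alpha}\le y^{-\alpha},
\]
with equality under \eqref{flory}. Points of weight greater than $1$ in these units are called \emph{heavy}.

Fix $\chi_0\in(1/3,\chi)$, and take $r$ and $K_0$ from Proposition \ref{prop:step}. Put $\ell_k=K_0^k$ and $S_k=M\ell_k^\chi$. Let $\Pi_k$ consist of the points of weight at most $S_k$.

\begin{lem}\label{lem:reg}
If $M$ is large, then each $\Pi_k$ is regular in units $(\ell_k,S_k)$. Its drift $\mu_k$ satisfies $|\mu_k-\mu_\infty|\le C\ell_k^{\chi-1}$ for some $\mu_\infty$.
\end{lem}

\begin{proof}
For $k=0$ take $\mu_0=0$. Straight paths give (R2). In units $(1,M)$, the total weight in the box of (R1) has mean $O(M^{-1/2})$, and $|\Delta x|-\kin\le1/2$. This gives (R1).

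For the induction step, apply Proposition \ref{prop:step} with $K=K_0$ and $S=K_0^\chi$. Then add the points with weights in $(S_k,S_{k+1}]$. Adding points cannot spoil (R2). The probability that one of them falls in the box of (R1) is at most $CM^{1/2-\alpha}$, where $C$ does not depend on $M$ or $k$. This is at most $\delta_0/2$ for large $M$. Finally, $|\mu_{k+1}-\mu_k|\le K_0S_k/\ell_k$, which is summable.
\end{proof}

Given $\ell\ge1$, let $k$ be minimal with $\ell_k\ge\ell$. The units $(\ell_k,S_k)$ and the natural units at scale $\ell$ differ by bounded factors, and all points that are not heavy belong to $\Pi_k$. So in natural units there are nonnegative variables $U(j,c,v)$ and $Z(j,c,v)$, determined by $\Pi_k$, with tails at most $Ce^{-x/C}$ and $Cx^{-r}$ respectively. They control paths and pairs with $\Delta t\le1$ that start in the sheared unit cell $(j,c,v)$:
\begin{align}
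A(\pi)-\Sigma(\pi)&\le\mu_\infty\Delta t-v\Delta x+v^2\Delta t/2+U(j,c,v),\label{lightup}\\
L(p,q)&\ge\mu_\infty\Delta t-\kin(p,q)-Z(j,c,v)\qquad\text{if }|\Delta x/\Delta t-v|\le1 .\label{fulllow}
\end{align}
Here $\Sigma(\pi)$ is the total weight of the heavy points on $\pi$.

Let $\pi$ have duration at most $1$. Cut it at its heavy points and at a time when $\osc(\pi)$ is attained. This produces at most $\Sigma(\pi)+2$ pieces. Before that time use \eqref{lightup} with $v=\pm\lfloor\osc(\pi)\rfloor$, the sign being that of the displacement. After it use $v=0$. Summing,
\begin{equation}\label{pathbound}
A(\pi)\le\mu_\infty\Delta t+C(\Sigma(\pi)+1)(U+1)-\tfrac12\osc(\pi)^2,
\end{equation}
where $U$ is the largest of the variables $U(j,c,v)$ that were used.

\begin{lem}\label{lem:box}
We have $\mu_\infty=\Lambda$. In natural units at any scale $\ell\ge1$, there is a variable $X\ge1$ with $\E X\le C$ for which the following bounds hold.

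Every path with $\Delta t\le1$ that starts in $[0,1]\times[-3,3]$ satisfies
\[
A(\pi)\le\Lambda\Delta t+X-\tfrac14\osc(\pi)^2 .
\]
Every pair with $\Delta t\le1$ and $p=(t,x)$, $t\in[0,1]$, satisfies
\[
L(p,q)\ge\Lambda\Delta t-\kin(p,q)-X(1+|x|+|\Delta x/\Delta t|).
\]
\end{lem}

\begin{proof}
We first prove the bounds with $\mu_\infty$ in place of $\Lambda$. The second follows from \eqref{fulllow}, since $\sup_{c,v}Z(j,c,v)/(1+|c|+|v|)$ has bounded mean.

For the first, let $R\ge1$ be dyadic. Let $\Sigma_R$ be the total heavy weight in $[0,2]\times[-R-3,R+3]$. Let $U_R$ be the largest of the $O(R^2)$ variables that can enter \eqref{pathbound} when $\osc(\pi)\le R$. It suffices to bound
\[
\sum_R\E\big(C(\Sigma_R+1)(U_R+1)-R^2/16\big)_+ .
\]
We have $\E\Sigma_R\le CR$. Since $\alpha>2$, we also have $\|\Sigma_R-\E\Sigma_R\|_2\le C\sqrt R$. Each moment norm of $U_R$ is $O(\log 2R)$. Now use $\E(Y-b)_+\le\E Y^p/b^{p-1}$, with $p=3$ for $Y=CR(U_R+1)$ and with $p=3/2$ for $Y=C|\Sigma_R-\E\Sigma_R|(U_R+1)$. The terms of the sum are $O(R^{-1/4}\log^32R)$, which is summable over dyadic $R$.

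The two bounds give $\E|L_T-\mu_\infty T|\le CT^\chi$, so $\mu_\infty=\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Work in natural units at scale $T$. Lemma \ref{lem:box} gives $|L_T-\Lambda|\le X$ and $\osc(\gamma_T)^2\le8X$. These are the upper bounds.

Now assume \eqref{flory}. Let $B$ be a large constant, so that points of weight greater than $B$ do not belong to $\Pi_k$. Let $E$ be the event that there is such a point in $[1/3,2/3]\times[1,2]$. Its probability is positive and does not depend on $T$. It is independent of $\Pi_k$ and of the points in $|x|<1$.

On $E$, route a path through such a point and use \eqref{fulllow}. For large $B$, Markov's inequality shows that, conditionally on $E$, both of the following hold with probability at least $1/2$. First, $L_T\ge\Lambda+3B/4$. Second, every path from $(0,0)$ to $(1,0)$ in $|x|<1$ has value at most $\Lambda+B/2$. In that case $\osc(\gamma_T)\ge1$. Since $\E L_T\le\Lambda$, both lower bounds follow.
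\end{proof}

\section{Contacts of near-optimal paths with a line}\label{sec:contact}
In this section $2<\alpha<5$, and $\chi,\xi$ are given by \eqref{flory}. For integers $m$ and $K$, we divide $[0,T]$ into $m$ equal \emph{windows} and into $K$ equal \emph{blocks} of length $\ell=T/K$.

\begin{prop}\label{prop:contact}
Fix $m\ge1$ and $\eta>0$. For every sufficiently large multiple $K$ of $m$ there is $T_0\ge K$ such that the following holds for $T\ge T_0$.

Let $\mathcal J$ be the set of blocks $I$ for which there is a path $\pi$, on some interval $[t_0,t_1]\subset[0,T]$, such that
\begin{itemize}
\item $I\subset[t_0+3T/m,\ t_1-3T/m]$ and $\df(\pi)\le K^{-4}\ell^\chi$;
\item $|\pi|\le\ell^\xi$ at $t_0$, at $t_1$, and at some time in $I$.
\end{itemize}
Then $\pr(|\mathcal J|>K^{1-\xi+\eta})\le1/8$.
\end{prop}

We need three lemmas. The first says that a good path has to collect large weights.

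\begin{lem}\label{lem:must}
Given $m,R,B$ and $\delta>0$, there is $\eps_1>0$ such that the following holds for all large $T$, in natural units at scale $T$. With probability at least $1-\delta$, every path that spans one window, starts in $[-R,R]$ and collects no weight greater than $\eps_1$ has value at most $\Lambda/m-B$.
\end{lem}

\begin{proof}
We use the original units. Apply Proposition \ref{prop:step} to $\Pi_k$ with a large integer $K'$ and $S=K'^{\chi_0}$, and add no new points. Then $\Pi_k$ is regular, with some drift $\mu'$, in units $(\ell',S')$, where
\[
\ell'=K'\ell_k,\qquad S'=\iota\,\ell'^\chi,\qquad\iota=MK'^{\chi_0-\chi}.
\]
The number $\iota$ can be made as small as we wish.

With a probability $c_0>0$ depending only on $\alpha$, the box $[\ell'/3,2\ell'/3]\times[-\ell'^\xi,\ell'^\xi]$ contains a point of weight greater than $4\ell'^\chi$. This event is independent of $\Pi_k$. The detour to such a point costs kinetic energy at most $3\ell'^\chi$. By (R2) and shear invariance,
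\[
\Lambda\ell'\ge\E L_{\ell'}\ge\mu'\ell'-CS'+c_0\ell'^\chi ,
\]
where $C$ is an absolute constant.

Given a large $n_0$ and then a large $T$, choose $k$ so that $T/m=n\ell'$ with $n_0\le n\le K_0n_0$. Apply Lemma \ref{lem:upper} in units $(\ell',S')$. Outside an event of probability $CRm(mn)^\xi\iota^{-1/2}e^{-n}$, every path that spans a window and starts in $[-RT^\xi,RT^\xi]$ has $\Pi_k$-value at most $\mu'T/m+CnS'$. If $\iota$ is small, this is at most
\[
\Lambda T/m-\tfrac12c_0n\ell'^\chi=\Lambda T/m-\tfrac12c_0n^{1-\chi}m^{-\chi}T^\chi .
\]
Fix such an $\iota$, then take $n_0$ large. With $\eps_1=M(mK_0n_0K')^{-\chi}$ we have $\eps_1T^\chi\le S_k$, and the lemma follows.
\end{proof}

The second lemma bounds the length of a good path at the resolution of the blocks. Write $\osc_j(\pi)$ for the oscillation of the restriction of $\pi$ to $[j,j+1]$.

\begin{lem}\label{lem:length}
Fix $\eta>0$ and use natural units at scale $\ell$. With probability tending to $1$ as $K\to\infty$, uniformly in $\ell\ge1$, every path in $[0,K]\times[-K,K]$ with $A(\pi)\ge\Lambda\Delta t-K$ satisfies
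\[
\sum_j\osc_j(\pi)\le K^{1+\eta}.
\]
\end{lem}

\begin{proof}
We use Martin's bound for greedy lattice animals \cite{M02}. Let $Y_z\ge0$, $z\in\Z^2$, be i.i.d. The largest sum of the $Y_z$ over a connected set of $n$ sites containing the origin has mean at most $Cn\int_0^\infty\pr(Y_0>y)^{1/2}\,\dd y$.

Let $Y_z$ be the total heavy weight in the unit cell $z$. Since $\alpha>2$, the integral is bounded uniformly in $\ell$. Put $\eta'=\eta/3$, and apply Markov's inequality for dyadic $n\le CK^2$. With probability tending to $1$, every connected set of $n\le CK^2$ cells containing the origin carries heavy weight at most $2K^{\eta'}n$. Also with probability tending to $1$, all the $O(K^3)$ variables $U(j,c,v)$ that can enter \eqref{pathbound} are at most $K^{\eta'}$.

Let $Q=\sum_j\osc_j(\pi)$. The cells met by $\pi$ lie in a connected set of $C(K+Q)$ cells containing the origin. Sum \eqref{pathbound} over the blocks and use the Cauchy--Schwarz inequality:
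\[
-K\le A(\pi)-\Lambda\Delta t\le CK^{2\eta'}(K+Q)-\frac{Q^2}{2K}.
\]
Hence $Q\le CK^{1+2\eta'}\le K^{1+\eta}$ for large $K$.
\end{proof}

The third lemma is a form of the statistical tilt symmetry \cite{SVBO}.

\begin{lem}\label{lem:tent}
In any units, let $p,q$ be deterministic points with $\Delta t\le K$, and let $t$ be a time strictly between theirs. The probability that two paths from $p$ to $q$, both of deficiency at most $d$, differ by more than $1$ at time $t$ is at most $8dK$.
\end{lem}

\begin{proof}
Let $x_0$ be the position of the chord at time $t$. Put
\[
\Psi(v)=\sup_\pi\{A(\pi)+v(\pi(t)-x_0)\}.
\]
Let $t_-,t_+$ be the time distances from $t$ to $p$ and to $q$, and let $\tau=t_-t_+/(t_-+t_+)\le K$. Shear the environment by the tent function that vanishes at the times of $p$ and $q$ and equals $v\tau$ at $t$. This shows that $\Psi(v)$ has the law of $\Psi(0)+v^2\tau/2$.

Thus $\Psi(v)+\Psi(-v)-2\Psi(0)$, which is nonnegative by convexity, has mean at most $v^2K$. On the event in question it is at least $v-2d$. Take $v=4d$ and use Markov's inequality.
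\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contact}]
For $y\in[0,T^\xi]$, define $\mathcal J(y)$ as $\mathcal J$ with the condition $|\pi|\le\ell^\xi$ replaced by $|\pi-y|\le\ell^\xi$. All the sets $\mathcal J(y)$ have the same law. Call a path \emph{admissible} if it witnesses $I\in\mathcal J(y)$ for some $I$ and $y$. We impose five conditions, each failing with probability at most $1/100$.

We begin in natural units at scale $T$. The first condition is $X\le B_0$, with $X$ from Lemma \ref{lem:box}. An admissible path has endpoints in $[-3,3]$, duration at least $6/m$ and deficiency at most $1$. By Lemma \ref{lem:box}, it stays in $[-R,R]$ for some $R=R(m)$. The same lemma gives $B=B(m)$ such that
\begin{equation}\label{floor}
L(p,q)>\Lambda\Delta t-B+1\qquad\text{for }p,q\in[0,1]\times[-R,R]\text{ with }\Delta t\ge1/m .
\end{equation}

The second condition is the event of Lemma \ref{lem:must} for these $m,R,B$. A subpath has no larger deficiency than the whole path. So by \eqref{floor}, an admissible path collects a weight greater than $\eps_1$ in every window that it spans.

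Call $(z,z')$ a \emph{marked pair} if $z$ and $z'$ are points of weight greater than $\eps_1$ in $[0,1]\times[-R,R]$, and $z'$ is later than $z$ by at least $1/m$. An admissible path spans two full windows on each side of its block $I$. It therefore passes through a marked pair whose times enclose $I$. The expected number of marked pairs is at most a constant depending only on $m$. The third condition is that their number is at most $100$ times this constant.

Now pass to natural units at scale $\ell$. The fourth condition is the event of Lemma \ref{lem:length}, with $\eta/2$ in place of $\eta$. The fifth is that, for every marked pair $(z,z')$, any two paths from $z$ to $z'$ of deficiency at most $K^{-3}$ differ by at most $1$ at all integer times in between. By the Mecke formula \cite{LP17} and Lemma \ref{lem:tent}, this fails with probability at most $C(m)/K$. Both conditions thus have the required probability when $K$ is large.

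Assume that all five conditions hold, and fix a marked pair. Consider the paths from $z$ to $z'$ that stay in $[-RK^\xi,RK^\xi]$ and have deficiency at most $K^{-4}$. Suppose there is at least one. For each block $[j,j+1]$ between $z$ and $z'$, let $H_j$ be the set of positions that these paths visit during the block.

For each $j$ choose one of these paths that comes within $1$ of $\sup H_j$ during block $j$. Let $\pi^+$ be the pointwise maximum of the chosen paths. Define $\pi^-$ in the same way, using $\inf H_j$ and the minimum. By crossing, $\df(\pi^\pm)\le K^{-3}$. Hence $|\pi^+(j)-\pi^-(j)|\le1$, and
\[
\operatorname{diam}H_j\le\osc_j(\pi^+)+\osc_j(\pi^-)+3 .
\]
By \eqref{floor}, $A(\pi^\pm)\ge\Lambda\Delta t-BK^\chi\ge\Lambda\Delta t-K$. Also $RK^\xi\le K$. So Lemma \ref{lem:length} applies to $\pi^\pm$, and
\[
\sum_j(\operatorname{diam}H_j+2)\le CK^{1+\eta/2}.
\]

If block $j$ belongs to $\mathcal J(y)$, then $y$ is within distance $1$ of $H_j$ for some marked pair. Therefore, with probability at least $15/16$,
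\[
K^{-\xi}\int_0^{K^\xi}|\mathcal J(y)|\,\dd y\le C(m)\,K^{1-\xi+\eta/2}.
\]
Averaging over $y$ and using Markov's inequality,
\[
\pr(|\mathcal J|>K^{1-\xi+\eta})\le\tfrac1{16}+C(m)K^{-\eta/2}\le\tfrac18 .\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:hardy}}\label{sec:main}
\begin{proof}[Proof of Theorem \ref{thm:hardy}]
Put $b=1-s\xi$. The assumption $s_\alpha\le s<1$ says exactly that
\[
1-\xi<b\le\chi .
\]
For a path $\pi$ and a time interval $I$, define
\[
\Gamma(\pi)=u\int\varphi_s(\pi(t))\,\dd t-\df(\pi),\qquad G(I)=\sup\Gamma(\pi),
\]
where the supremum is over all paths on subintervals of $I$. Then $0\le G(I)\le u|I|$, and $G(I)$ depends only on the points with times in $I$.

Cut a path into pieces $\pi_i$, and let $\bar\pi$ be obtained by replacing each piece with a geodesic between the same endpoints. Then
\begin{equation}\label{split}
\Gamma(\pi)=\sum_i\Gamma(\pi_i)-\df(\bar\pi).
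\end{equation}
In particular $G$ is subadditive. It is therefore Lipschitz in the endpoints of $I$.

Suppose that $\pr(G([0,T])>x)\le1/4$. Let $\tau_0=0$ and $\tau_{i+1}=\inf\{t>\tau_i:G([\tau_i,t])>x\}$. By continuity and subadditivity, $G([0,T])>kx$ implies $\tau_k<T$. The strong Markov property of $\Pi$ gives
\begin{equation}\label{geom}
\pr(G([0,T])>kx)\le4^{-k}\qquad(k=1,2,\dots).
\end{equation}
So it suffices to find $\iota>0$ and $u>0$ such that
\begin{equation}\label{goal}
\pr\big(G([0,T])>\iota T^b\big)\le1/4\qquad\text{for all }T>0 .
\end{equation}
The theorem then holds with $u_0=u$ and $G_T=G([0,T])$.

Fix $\eta>0$ with $1-\xi+\eta<b$. We will choose $m\ge2$, then $K$, then $\iota$, and finally $u$. Let $T_0$ be given by Proposition \ref{prop:contact}. If $u\le\iota T_0^{b-1}$, then \eqref{goal} is trivial for $T\le T_0$.

Let $T>T_0$, and assume \eqref{goal} for all lengths up to $T/2$. By \eqref{geom} and Proposition \ref{prop:contact}, with probability at least $3/4$ we have all of the following, for an absolute constant $C$:
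\begin{gather*}
|\mathcal J|\le K^{1-\xi+\eta},\qquad G(I)\le g_1:=C\iota\,\ell^b\log K\ \text{ for every block }I,\\
G(I)\le g_2:=C\iota\,(T/m)^b\log m\ \text{ for every window }I .
\end{gather*}
Assume this event. Let $\pi$ be a path on a subinterval of $[0,T]$, and let $\mathcal S$ be the strip $|x|\le\ell^\xi$. Outside $\mathcal S$ we have $\varphi_s\le\ell^{b-1}$. So the total reward that $\pi$ earns there is at most $uK\ell^b$.

If $\pi$ never visits $\mathcal S$, then $\Gamma(\pi)\le uK\ell^b$. Otherwise let $\pi'$ be its restriction to the interval $[t_0,t_1]$ between its first and last visits. By \eqref{split},
\[
\Gamma(\pi)\le\Gamma(\pi')+uK\ell^b .
\]
We may assume that $\Gamma(\pi')>0$.

Cut $\pi'$ at the ends of the blocks and, in each block in which it visits $\mathcal S$, at one such visit. There are at most $2K$ pieces, each lying within one block. By \eqref{split}, the resulting path $\bar\pi$ has
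\[
\df(\bar\pi)\le2Kg_1\le K^{-4}\ell^\chi ,
\]
provided that $\iota$ is small in terms of $K$. Here we used $b\le\chi$ and $\ell\ge1$. The path $\bar\pi$ begins and ends in $\mathcal S$, and it visits $\mathcal S$ in every block in which $\pi'$ does. Hence, among the blocks contained in $[t_0+3T/m,\,t_1-3T/m]$, the path $\pi'$ visits $\mathcal S$ only in those that belong to $\mathcal J$.

The other blocks contained in that interval contribute at most $uK\ell^b$ in total. The remainder of $[t_0,t_1]$ is covered by ten windows, in at most ten pieces. Using \eqref{split} once more,
\begin{align*}
G([0,T])&\le2uK\ell^b+K^{1-\xi+\eta}g_1+10g_2\\
&=T^b\Big(2uK^{1-b}+C\iota K^{1-\xi+\eta-b}\log K+10C\iota\,m^{-b}\log m\Big).
\end{align*}
Choose $m$ so that the third term in the bracket is at most $\iota/3$. Choose $K$ so that the second term is at most $\iota/3$ and Proposition \ref{prop:contact} applies. Neither choice depends on $\iota$. Then choose $\iota$ as required above. Finally choose $u\le\iota T_0^{b-1}$ so that the first term is at most $\iota/3$. This proves \eqref{goal} for $T$ and completes the induction.
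\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $2<\alpha<5$. Theorem \ref{thm:hardy} with $s=s_\alpha$ gives $\E L_T^u\le\E L_T+CT^\chi$ for $u\le u_0$. Hence $\Lambda(u)=\Lambda$ for these $u$. The same conclusion holds for every potential bounded by $u_0\varphi_{s_\alpha}$. This covers all $s\ge s_\alpha$, as well as weak attractions of finite range.

Conversely, suppose that $\alpha<5$ and $s<s_\alpha$, or that $\alpha\ge5$ and $s<1$. In both cases Theorem \ref{thm:exp} provides upper bounds with exponents $\chi$ and $\xi=(1+\chi)/2$ such that $1-s\xi>\chi$. Evaluate the reward on the unperturbed geodesic $\gamma_T$. By Jensen's inequality,
\[
\E L^u_T\ge\E L_T+uT\,\E(1+\osc(\gamma_T))^{-s}\ge\Lambda T-CT^\chi+cuT^{1-s\xi}.
\]
For any $u>0$ the right side exceeds $\Lambda T$ when $T$ is large. By superadditivity, $\Lambda(u)\ge\E L^u_T/T>\Lambda$.
\end{proof}

\appendix
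\section{An auxiliary estimate}\label{sec:aux}
\begin{proof}[Proof of Lemma \ref{lem:upper}]
Cut a path into successive pieces. A piece ends as soon as one of three things happens: its duration reaches $1$, its displacement reaches $\rho-1$, or its quantity $A-\mu\Delta t+|\Delta x|$ reaches or exceeds $3/2$.

In the third case call the piece \emph{special}. The quantity is then at most $5/2$, because weights are at most $1$. A special piece contains a Poisson point, so there are finitely many pieces. Call a non-special piece \emph{wide} if its displacement is $\rho-1$, and \emph{long} otherwise. There are at most $n+1$ long pieces, counting the last one.

The oscillation of the path is at most the sum of the oscillations of its pieces. So a special, wide or long piece contributes to $A-\mu\Delta t+\osc/2$ at most
\[
5/2+\rho/2,\qquad2-\rho/2,\qquad3/2+\rho/2,
\]
respectively.

Record the type of each piece and the unit cell in which it starts. Given the earlier cells, there are at most $6\rho$ choices for the next one. Each special piece witnesses the failure of (R1) in a translated box determined by its cell. These failures are increasing events, and the special pieces witness them with disjoint sets of points.

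We use the van den Berg--Kesten inequality for Poisson processes \cite{vdB96}. It states that the probability that increasing events occur disjointly is at most the product of their probabilities. So a given record with $k$ special pieces occurs with probability at most $\delta_0^k$. Put
\[
a_1=6\rho\,\delta_0e^{5/2+\rho/2},\qquad a_2=6\rho\,e^{2-\rho/2},\qquad a_3=6\rho\,e^{3/2+\rho/2}.
\]
Since $\rho=20$, we have $a_2\le1/4$. Fix $\delta_0$ so that $a_1\le1/4$. Summing over all records,
\[
\E e^{U_n}\le\sum_{k\le n+1}a_3^k\,(1-a_1-a_2)^{-k-1}\le e^{Cn}.\qedhere
\]
\end{proof}

\end{document}
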